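\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\BB{\mathbb B}
\def\DD{\mathbb D}
\def\cH{\mathcal H}
\def\cP{\mathcal P}
\def\cG{\mathcal G}
\def\eps{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}

\title{A B\'ezout theorem for elliptic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a real-analytic manifold, the nodal hypersurface of an eigenfunction obeys the same volume bound as the zero set of a polynomial. In codimension two the polynomial model is B\'ezout's theorem. It fails for general analytic functions, but is recovered if small oscillations are discarded. We show that for singular sets of solutions of elliptic systems nothing has to be discarded. For every elliptic operator with analytic coefficients, of any order and any rank, the codimension two measure of the singular set of a solution is at most a constant times the square of its doubling index, even if points are weighted by their squared multiplicities. This is the bound conjectured by F.-H.~Lin for scalar equations of second order. It yields estimates of optimal order for eigensections of all self-adjoint analytic elliptic differential operators. The proof combines a quantitative absence of common factors with an almost conservation law for Monge--Amp\`ere masses across scales.
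\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Measuring singular sets}
This paper is about the extent to which solutions of elliptic systems obey the rules of algebraic geometry. The role of the degree is played by the growth rate of a solution. The objects to be counted are the points at which the solution vanishes together with all its Cauchy data.

Let $B_r\subset\R^n$, $n\ge2$, be the ball of radius $r$ centered at the origin. Let $D=\sum_{|\alpha|\le q}a_\alpha(x)\partial^\alpha$ be an operator of order $q\ge1$ acting on vector-valued functions. Its coefficients are real or complex matrices, real-analytic near $\overline{B_2}$. We assume that $D$ is \emph{elliptic}: the matrix $\sum_{|\alpha|=q}a_\alpha(x)\xi^\alpha$ is injective for all real $\xi\neq0$. Overdetermined systems are allowed.

For a solution $u\not\equiv0$ of $Du=0$, let $\ord_xu$ be its vanishing order at $x$. The \emph{singular set} of $u$ and the \emph{multiplicity} of a singular point are
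\[
\Sing(u)=\{x:\ \ord_xu\ge q\},\qquad m_x(u)=\ord_xu-q+1 .
\]
For $q=1$ this is the zero set of $u$, and for $q=2$ it is $\{u=0,\ \nabla u=0\}$. We write $\cH^k$ for the $k$-dimensional Hausdorff measure.

\begin{theorem}\label{thm:main}
Let $u\not\equiv0$ be a bounded solution of $Du=0$ in $B_2$, and suppose that $\sup_{B_2}|u|\le e^N\sup_{B_1}|u|$ with $N\ge1$. Then
\begin{equation}\label{eq:main}
\int_{\Sing(u)\cap B_1}m_x(u)^2\,d\cH^{n-2}(x)\le CN^2,
\end{equation}
where $C$ depends only on $D$.
\end{theorem}

Inequality \eqref{eq:main} is what B\'ezout's theorem would give if the derivatives of $u$ of order less than $q$ were polynomials of degree $N$ without a common factor. Dropping the multiplicities, we get $\cH^{n-2}(\Sing(u)\cap B_1)\le CN^2$. For scalar equations of second order this inequality was conjectured by Lin \cite[Section 3, Conjecture 2]{Lin}. Earlier work is reviewed in Subsection \ref{sub:disc}.

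\subsection{B\'ezout theorem for eigensections}
Let $M$ be a compact connected real-analytic Riemannian manifold of dimension $n\ge2$, and let $E\to M$ be an analytic vector bundle with an inner product. Let $D$ be a self-adjoint elliptic differential operator of order $q$ on sections of $E$, with analytic coefficients. If $\partial M\ne\emptyset$, we assume that the boundary is analytic, $q$ is even and the principal symbol is positive definite, and we impose Dirichlet conditions.

\begin{theorem}[B\'ezout for eigensections]\label{thm:eig}
If $Ds=\lambda s$ and $s\not\equiv0$, then
\[
\int_{\Sing(s)}m_x(s)^2\,d\cH^{n-2}(x)\le C(|\lambda|+1)^{2/q},
\]
where $C$ depends only on $M,E,D$.
\end{theorem}

The theorem applies, for instance, to the Hodge Laplacian, the Lam\'e system and the clamped plate. For operators of first order, such as Dirac operators, it controls the whole zero set.

\begin{cor}\label{cor:dirac}
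If $q=1$, then every eigensection with eigenvalue $\lambda$ satisfies $\cH^{n-2}(\{s=0\})\le C(|\lambda|+1)^2$.
\end{cor}

On surfaces the estimate has the form of Courant's bound.

\begin{cor}\label{cor:courant}
Let $n=2$ and let $D$ be non-negative. An eigensection corresponding to the $j$-th eigenvalue has at most $Cj$ singular points, counted with squared multiplicities.
\end{cor}

\subsection{Lin and B\'ezout: discussion}\label{sub:disc}
Donnelly and Fefferman \cite{DF} proved that on an analytic manifold the nodal set of a Laplace eigenfunction has $\cH^{n-1}$-measure $O(\sqrt\lambda)$. Kukavica \cite{Kuk} extended this to operators of higher order. Both proofs rest on Jensen's formula, which bounds the number of zeros of a holomorphic function by its growth. For the common zeros of two functions no such bound exists, as Cornalba and Shiffman showed \cite{CS}.

Buhovsky, Payette, I.~Polterovich, L.~Polterovich, Shelukhin and Stojisavljevi\'c \cite{BP} found a way around this obstacle. They proved Courant and B\'ezout estimates for arbitrary elliptic operators on vector bundles, with zeros counted \emph{coarsely}, so that oscillations below a threshold $\delta$ are ignored. This gave an answer to Arnold's problem of extending Courant's theorem to systems \cite[Problem 2003-10]{Arn}. Their bounds blow up as $\delta\to0$. They show that for smooth metrics the ordinary counts can be infinite, and in \cite[Section 1.5]{BP} they raise the question of the analytic case for Betti numbers. Theorem \ref{thm:eig} identifies a quantity for which analyticity makes the threshold unnecessary, for differential operators of every order and rank.

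Singular sets have been studied mostly for scalar equations of second order. Non-effective bounds in terms of $N$ were obtained in \cite{HHL,HHHN}, and Naber and Valtorta \cite{NV} proved the bound $e^{CN^2}$. See \cite{LM,FG} for the related problem of propagation of smallness. For harmonic functions, Shen and Zhuge \cite{SZ} recently proved a near-quadratic bound, and the sharp bound is the subject of the preprint \cite{Sharp}. We therefore claim no novelty for scalar equations of second order.

For systems of first order, B\"ar \cite{Bar1,Bar2} showed that the zero set has locally finite $\cH^{n-2}$-measure. Han, Hardt and Lin \cite{HHL2} obtained non-effective bounds for equations of higher order. We know of no earlier bound with an explicit dependence on $N$ for general elliptic systems, even in the plane. The standard tools of the second order theory are the monotonicity of the frequency and identities for $\Delta\log|\nabla u|$. Neither is available for a general operator, and we use neither.

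Several ideas in the proof are borrowed. The use of B\'ezout's theorem on complexified planar sections goes back to \cite{HHL}. B\"ar \cite{Bar1} showed by a resultant argument that the leading Taylor terms of a solution of a Dirac equation have no common factor. Points where a plurisubharmonic function has large density are placed on a curve of low degree by the $L^2$ method of Bombieri \cite{Bom} and Demailly \cite{Dem}. Our counting argument can be viewed as a multiscale relative of Demailly's self-intersection inequality \cite{Dem}.

\subsection{Optimality of the main results}
The exponents in our theorems cannot be improved, even without multiplicities.

\begin{ex}
Let $q$ be even and $D=\Delta^{q/2}$ on $\R^n/\mathbb Z^n$, where $\Delta$ is the non-negative Laplacian. The eigenspaces of $\Delta$ on $\R^2/\mathbb Z^2$ have unbounded dimension, so some eigenfunction $v$ vanishes to order at least $q$ at the origin. The function $v(jx_1,jx_2)$ is an eigenfunction of $D$ with $\lambda\asymp j^q$. Its singular set has measure at least $j^2$. For $q=1$, take $D=d+d^*$ and $s=\lambda f+df$, where $f=\sin(2\pi jx_1)\sin(2\pi jx_2)$ and $\Delta f=\lambda^2f$.
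\end{ex}

It is also essential that all the Cauchy data vanish.

\begin{ex}
The map $u=(x_1,\ x_1+e^{k(x_1-3)}\cos kx_2)$ has harmonic components and satisfies the hypothesis of Theorem \ref{thm:main} with $N$ independent of $k\ge1$. Its zero set has codimension two, and its measure in $B_1$ is of order $k$.
\end{ex}

Finally, analyticity cannot be replaced by smoothness. An elliptic equation with smooth coefficients may have a non-zero solution which vanishes on an open set \cite{Plis}.

\subsection{Bounds on planar sections}
Theorem \ref{thm:main} reduces to the case of a real system of first order,
\[
\cP=\sum_{j=1}^nA_j\partial_j+A_0,\qquad A(z,\zeta)=\sum_{j=1}^nA_j(z)\zeta_j,
\]
acting on functions with $l$ components. We write $\BB(z,r)$ and $\BB_r$ for complex balls, and call a holomorphic function \emph{real} if it takes real values at real points. Fix $\Theta\ge1$.

\begin{dfn}
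The operator $\cP$ is \emph{admissible} on $\BB_r$ if its coefficients are real and holomorphic there, $\|A(z,\zeta)\|\le\Theta|\zeta|$, $\|A_0\|\le\Theta$, and $|A(x,\xi)v|\ge\Theta^{-1}|\xi||v|$ for real $x,\xi,v$.
\end{dfn}

Let $G(2,n)$ be the Grassmannian of real $2$-planes with its invariant probability measure. The technical core of the paper is the following statement.

\begin{theorem}\label{thm:planes}
Let $\cP$ be admissible on $\BB_4$, and let $F$ be a real holomorphic solution of $\cP F=0$ with $|F|\le1$ on $\BB_4$ and $\sup_{\BB_1}|F|\ge e^{-N}$, $N\ge1$. For every $\eps>0$ there are balls $B(x_k,r_k)$, none if $n=2$, with
\[
x_k\in B_{1/2},\qquad r_k\le\eps,\qquad \sum_kr_k^{n-2}\le\eps,
\]
and with the following property. Let $Z'$ be the set of zeros of $F$ in $B_{1/2}$ outside these balls. To each $x\in Z'$ one can assign, in a Borel way, a set $\cG_x\subset G(2,n)$ of measure at least $1-\eps$, so that for all $V\in G(2,n)$ and $y\in\R^n$
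\[
\sum_{x\in Z'\cap(y+V):\ V\in\cG_x}(\ord_xF)^2\le CN^2 .
\]
The constant $C$ depends only on $n,l,\Theta,\eps$.
\end{theorem}

\subsection{Ideas of the proof}
B\'ezout's bound fails for a holomorphic map $F$ when its components nearly share a factor. The proof rests on two observations.

\medskip\noindent
{\bf Fact 1.} A real solution has no common factor. Suppose that $F=PG$, where $P\ge0$ has a real zero. Then $\cP(F\log P)=A(x,\nabla P)G$ is analytic. By elliptic regularity $F\log P$ is analytic, which is absurd. This argument is stable when $P$ is the product of two conjugate linear forms. An approximate common factor must be nearly characteristic, and if it depends on only two variables, this forces it to be nearly linear.

\medskip\noindent
{\bf Fact 2.} Suppose that a plurisubharmonic function on $\C^2$ behaves like $\nu\log|z|$ over $\ell$ consecutive scales, with an error $a\nu$. Then its Monge--Amp\`ere mass in a ball of the middle scale is $\nu^2(1+O(a/\ell))$, whatever happens deeper inside. We call such a range of scales a \emph{neck}.

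\medskip
Outside a set of small content, $\log|F|$ depends essentially on two variables at every small scale. We regularize $\log|F|$ by a decreasing sequence of bounded plurisubharmonic functions $\Psi_j$. They are designed so that each $\Psi_j$ follows $\log|F|$ through a long neck around each zero. On a planar section the mass of $\Psi_0$ is $O(N^2)$, while for large $j$ the mass of $\Psi_j$ detects every zero. Fact~1 bounds the error $a$ in the necks. Fact~2 then shows that each refinement multiplies the mass near the zeros by at most $1+\eps_j$, where $\sum\eps_j<\infty$. The exceptional set is handled by iteration.

\subsection*{Plan of the paper}
Section \ref{sec:prelim} collects standard tools and proves Fact 2. Section \ref{sec:factor} contains the quantitative form of Fact 1. Theorem \ref{thm:planes} is proved in Section \ref{sec:count}, Theorem \ref{thm:main} in Section \ref{sec:main}, and the results on eigensections in Section \ref{sec:appl}.

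\section{Preliminaries}\label{sec:prelim}

In Sections \ref{sec:prelim}--\ref{sec:count}, the positive constants $c,C$ depend only on $n,l,\Theta$, unless stated otherwise. We write $\DD_r$ for the disc of radius $r$ in $\C$ and abbreviate plurisubharmonic to psh. The \emph{content} $|Y|_1$ of a set $Y$ is the infimum of the sums of diameters of countable covers of $Y$.

\subsection{Plurisubharmonic functions}
If $\psi$ is psh, then $\sup_{\BB(z,r)}\psi$ is a convex function of $\log r$. Hence, if $\psi\le0$ on $\BB(z,1)$ and $0<r,\theta<1$, then
\begin{equation}\label{eq:thicken}
\psi\le-\Lambda\ \text{ on }\BB(z,r)\quad\Longrightarrow\quad\psi\le-\theta\Lambda\ \text{ on }\BB(z,r^\theta).
\end{equation}
Suppose that $\psi\le0$ in a domain and $\psi\ge-\nu$ at some point of a compact subset $K$. Convexity along a chain of balls gives
\begin{equation}\label{eq:chain}
\sup_{\BB(z,r)}\psi\ge-C\nu\log(2/r),\qquad z\in K,\ r\le1,
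\end{equation}
for balls contained in the domain. Here $C$ depends on the domain and on $K$. We also use the following classical results.

\smallskip\noindent
(P1) \emph{Cartan's estimate} \cite{Lev}. Let $v\le0$ be subharmonic in $\DD_1$. If $v\le-\Lambda$ on a subset of $\overline{\DD}_{1/2}$ of content at least $\delta$, then $v\le-c\Lambda/\log(2/\delta)$ on $\overline{\DD}_{1/2}$.

\smallskip\noindent
(P2) \emph{The Ohsawa--Takegoshi theorem} \cite{OT}. Let $v$ be psh in a ball $\BB\subset\C^2$ and $v(w)>-\infty$. There is a holomorphic function $f$ with $f(w)=e^{v(w)}$ and $\int_\BB|f|^2e^{-2v}\le C(\BB)$.

\smallskip\noindent
(P3) \emph{The Chern--Levine--Nirenberg inequality} (see \cite{BT}). If $v$ is bounded and psh in a ball $\BB\subset\C^k$ and $K\Subset\BB$, then $\int_K(dd^cv)^k\le C(K,\BB)\sup|v|^k$.

\smallskip\noindent
(P4) \emph{The comparison principle} \cite{BT}. Let $v,v'$ be continuous and psh near a closed ball in $\C^k$, with $v\ge v'$ on its boundary. Then, inside the ball, $\int_{\{v<v'\}}(dd^cv')^k\le\int_{\{v<v'\}}(dd^cv)^k$.

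\smallskip
We normalize $d^c$ so that $(dd^c\log|z|)^2$ is the unit point mass in $\C^2$.

\begin{lemma}\label{lem:neck}
Let $0<2a<\ell$. Let $v$ be continuous and psh near $\{|z|\le e^\ell\}\subset\C^2$, with $v\ge-a$ on $\{|z|=1\}$.
\begin{enumerate}
\item If $v\le\ell+a$ for $|z|\le e^\ell$, then $\int_{\BB_1}(dd^cv)^2\le(1+2a/\ell)^2$.
\item If $v\le-\ell+a$ for $|z|\le e^{-\ell}$, then $\int_{\BB_1}(dd^cv)^2\ge(1-2a/\ell)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $a'>a$ and $\kappa=1+2a'/\ell$. Outside $\BB_1$, replace $v$ by $\max(v,\kappa\log|z|-a')$. The new function is psh. It equals $v$ near $\overline\BB_1$ and equals $\kappa\log|z|-a'$ near $\{|z|=e^\ell\}$. By Stokes' theorem its total mass is $\kappa^2$. Let $a'\to a$.

(2) Take $0<\kappa<1-2a/\ell$ and $v'=\kappa\max(\log|z|,-\ell)-a$. The measure $(dd^cv')^2$ has mass $\kappa^2$ and is supported on $\{|z|=e^{-\ell}\}$, where $v<v'$. Apply (P4) in $\BB_1$.
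\end{proof}

\subsection{Analytic systems}
We need three standard facts.

\smallskip\noindent
(A1) \emph{Analytic regularity} \cite{MN}. Let $\cP$ be admissible on $\BB_1$, let $h$ be holomorphic there, and let $\cP^*\cP H=\cP^*h$ in $B_1$. Then $H$ extends holomorphically to $\BB_c$, and $\sup_{\BB_c}|H|\le C(\|H\|_{L^2(B_1)}+\sup_{\BB_1}|h|)$.

\smallskip\noindent
(A2) \emph{The Cauchy--Kovalevskaya estimate.} Let $0<\varrho\le1$. Let $F$ be holomorphic in $\BB_\varrho$ and satisfy $\partial_1F=\sum_{j\ge2}K_j\partial_jF+K_0F$, where the matrices $K_j$ are holomorphic and $\|K_j\|\le1/\varrho$. Then
\[
\sup_{\BB_{c\varrho^2}}|F|\le C\sup_{\BB_\varrho\cap\{z_1=0\}}|F| .
\]
The general case follows from the case $\varrho=1$ by dividing $z_1$ by $\varrho^2$ and the other variables by $\varrho$.

\smallskip\noindent
(A3) \emph{The two constants theorem.} If $W$ is holomorphic and $|W|\le1$ in $\BB_1$, then $\sup_{\BB_{1/2}}|W|\le C\|W\|_{L^2(B_1)}^c$.

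\section{Absence of approximate common factors}\label{sec:factor}

\subsection{Hyperplanes}
We first show that a real solution cannot be very small on a complex hyperplane.

\begin{prop}\label{prop:hyper}
Let $\cP$ be admissible on $\BB_1$, and let $F$ be a real holomorphic solution with $|F|\le1$ and $\sup_{\BB_{1/2}}|F|\ge e^{-\nu}$, $\nu\ge1$. Let $|\kappa|\le C_0$ and $|\operatorname{Im}\kappa|\ge1/C_0$. Then
\[
\epsilon:=\sup_{\BB_1\cap\{z_1+\kappa z_2=0\}}|F|\ge e^{-C\nu},
\]
where $C$ may also depend on $C_0$.
\end{prop}

\begin{proof}
After a real linear change of variables we may assume that $\kappa=i$. We shall shrink the ball several times by constant factors. By \eqref{eq:chain}, the supremum of $|F|$ over each of these balls is at least $e^{-C\nu}$.

Use $z_\pm=z_1\pm iz_2$ and $t=(z_3,\dots,z_n)$ as coordinates. Since $F$ is real, $|F|\le\epsilon$ on both hyperplanes $\{z_\pm=0\}$. Put
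\[
S(z_+,z_-,t)=F(0,z_-,t)+F(z_+,0,t)-F(0,0,t).
\]
Then $|S|\le3\epsilon$, and $f=F-S$ vanishes on both hyperplanes. Hence $f=PG$, where $P=z_1^2+z_2^2$ and $G$ is holomorphic with $|G|\le C$. The function $U=f\log P$ is Lipschitz on a real ball $B_c$, and
\[
\cP U=h+e,\qquad h=A(z,\nabla P)G,\qquad e=-(\cP S)\log P .
\]
Here $h$ is holomorphic and bounded, and $\|e\|_{L^2}\le C\epsilon$.

If $c$ is small, ellipticity and Plancherel's theorem give $\|V\|_{H^1}\le C\|\cP V\|_{L^2}$ for $V\in H^1_0(B_c)$. By the Lax--Milgram lemma there is $V\in H_0^1(B_c)$ with $\cP^*\cP V=\cP^*e$ and $\|V\|_{H^1}\le C\epsilon$. By (A1), the function $H=U-V$ is holomorphic and bounded by $C$ on a smaller complex ball.

For each component $f_k$ of $f$, the function
\[
W=f_k^2\,\frac{\partial_1P}{P}-(f_k\,\partial_1H_k-H_k\,\partial_1f_k)
\]
is holomorphic and bounded, because $P$ divides $f_k$. At real points it equals $f_k\partial_1V_k-V_k\partial_1f_k$. By (A3), $|W|\le C\epsilon^c$ on a ball $\BB_{4b}$, where $b>0$ is a constant.

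Suppose that $\epsilon\le e^{-C'\nu}$ with $C'$ large. Then there are $k$ and $z^0\in\BB_{b/4}$ with $|f_k(z^0)|\ge e^{-C\nu}$. Freeze $z_j=z_j^0$ for $j\ge2$. By (P1), there is a circle $|z_1|=b'$, with $b/2\le b'\le b$, on which $|f_k|\ge e^{-C\nu}$. Both zeros $\pm iz_2^0$ of $P$ lie inside it. Since $W/f_k^2=\partial_1P/P-\partial_1(H_k/f_k)$, we obtain
\[
4\pi=\Big|\oint\frac{W}{f_k^2}\,dz_1\Big|\le C\epsilon^ce^{C\nu}.
\]
This is impossible if $C'$ is large enough.
\end{proof}

\subsection{Cylinders}
Write $z=(w,t)\in\C^2\times\C^{n-2}$. The next proposition is the only place in the proof of Theorem \ref{thm:planes} where the equation enters.

\begin{prop}\label{prop:cyl}
There are constants $R\ge100$ and $L_*$ with the following property. Let
\[
L\ge L_*,\qquad e^{-L}\le\rho\le e^{-L/2},\qquad r=\rho^{1/(10n)},\qquad \Lambda=L^{1/10}.
\]
Let $\cP$ be admissible on $\BB_R$, with $\|A_j(z)-A_j(0)\|\le\rho^{3/4}$ for $1\le j\le n$. Let $F$ be a real holomorphic solution and let $\nu\ge1$. Suppose that $\psi=\nu^{-1}\log|F|$ satisfies $\psi\le0$ on $\BB_R$ and $\sup_{\BB_1}\psi\ge-2\log R$. Put
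\[
g(w)=\max_{|t|\le R/4}\psi(w,t),\qquad Y=\{w\in\BB_1:\ g\le-\Lambda\text{ on }\BB(w,r)\}.
\]
Then $|Y|_1\le L^{-2}$.
\end{prop}

Consider the polynomial $p(\zeta)=\det\big(A(0,\zeta)^{\mathsf T}A(0,\zeta)\big)$, where $\zeta\in\C^2\times\{0\}$ and the transpose involves no conjugation. It is homogeneous of degree $2l$, has bounded coefficients, and is at least $c$ on the real unit circle. Therefore
\begin{equation}\label{eq:roots}
p(\zeta)=p_0\prod_{j=1}^{2l}(\zeta_2-\kappa_j\zeta_1),\qquad p_0\ge c,\quad|\kappa_j|\le C_0,\quad|\operatorname{Im}\kappa_j|\ge1/C_0 .
\end{equation}
Every line $\{w_1+\kappa_jw_2=\mathrm{const}\}$ which meets $\BB_3$ contains a real point of norm at most $C_1$, where $C_1$ depends only on $C_0$. We fix $R=100(C_1+1)$.

In the rest of this section $L$ is large, and we assume for contradiction that $|Y|_1>L^{-2}$. Put $\tau=L^{-11}$. The first step does not use the equation.

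\begin{lemma}\label{lem:disc}
There is a holomorphic map $\gamma:\DD_1\to\BB_3\subset\C^2$ with $|\gamma'|\le1$, which in suitable unitary coordinates has the form $\gamma(\lambda)=(a_0+c\tau\lambda,\,b(\lambda))$, such that
\[
g\le-\Lambda_1\ \text{ on the $r/2$-neighbourhood of }\gamma(\DD_{3/4}),\qquad\Lambda_1=c\Lambda/\log L .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: an algebraic curve.} Put $\delta=L^{-30}$, and let $w^1,\dots,w^m$ be a maximal $\delta$-separated subset of $Y$. Then $m\le C\delta^{-4}$. Choose $r_j$ so that the maximum of $g$ on $\overline\BB(w^j,r_j)$ equals $-\Lambda/10$, and let it be attained at $\hat w^j$. By the definition of $Y$ and by \eqref{eq:chain}, we have $r\le r_j\le e^{-c\Lambda}$.

Apply (P2) to $v=Lg$ on $\BB_8$ at the points $\hat w^j$, and call the resulting functions $f_j$. Let $f=\sum\alpha_jf_j$, with $\alpha_j$ independent and uniformly distributed in $\DD_1$. The probability that $|f(\hat w^j)|<|f_j(\hat w^j)|/(2m)$ is at most $(2m)^{-2}$. So we can choose the coefficients in such a way that
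\[
|f(\hat w^j)|\ge e^{-L\Lambda/10}/(2m)\quad\text{for all }j,\qquad\int_{\BB_8}|f|^2e^{-2Lg}\le Cm^2 .
\]
The mean value inequality gives $|f|\le Cm$ on $\BB_7$ and $|f(w^j)|\le Cmr^{-2}e^{-L\Lambda}$. Note that $\log m$ and $\log(1/r)$ are at most $L$, which is negligible compared with $L\Lambda$. Take the Taylor polynomial of $f$ of degree $d=\lceil L^2\rceil$, which differs from $f$ by at most $Cm2^{-d}$ on $\BB_3$, and divide it by $Cm$. We obtain a polynomial $P$ with
\[
|P|\le1\ \text{ on }\BB_3,\qquad|P(w^j)|\le e^{-0.9L\Lambda},\qquad|P(\hat w^j)|\ge e^{-0.2L\Lambda}.
\]
If $P$ had no zeros in $\BB(w^j,2r_j)$, then Harnack's inequality for $-\log|P|$ on the complex line through $w^j$ and $\hat w^j$ would give $0.2\ge0.9/3$. Hence $P$ has a zero $y^j$ in this ball. The points $y^j$ are $\delta/2$-separated. Since $3r_j\le r_j^{1/2}$, implication \eqref{eq:thicken} gives
\begin{equation}\label{eq:deepzeros}
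g\le-\Lambda/20\quad\text{on }\BB(y^j,r).
\end{equation}

\emph{Step 2: a disc in the curve.} Let $P_0$ be the square-free part of $P$. Choose unitary coordinates $(a,b)$ in which $P_0$ is, up to constant factors, monic in each variable. Call a value $a$ exceptional if $P_0(a,\cdot)$ has a multiple root or vanishes at $4$ or $-4$. There are at most $Cd^2$ such values. Define exceptional values of $b$ symmetrically.

The points both of whose coordinates are within $2\tau$ of exceptional values form a set of content at most $Cd^4\tau\le CL^{-3}$. The balls $\BB(w^j,\delta)$ cover $Y$, and $|Y|_1>L^{-2}$. Hence at least $cL^{-2}/\delta=cL^{28}$ of the points $y^j$ have a coordinate at distance at least $\tau$ from the exceptional values. We may assume that for half of them it is the coordinate $a$.

The branch $b(a)$ of $\{P_0=0\}$ through such a point is holomorphic in a disc of radius $\tau$. It omits the values $\pm4$ and has modulus at most $2$ at the center. By Schottky's theorem it is bounded by $C$ on the disc of radius $\tau/2$. So $|b'|\le C/\tau$ on the disc of radius $\tau/4$.

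Divide the relevant part of the $a$-plane into $C\tau^{-2}$ squares whose side is a sufficiently small multiple of $\tau$. There are at most $d$ branches over each square. Hence some branch over some square contains $J\ge cL^{28}\tau^2/d\ge L$ of our points. We parametrize this branch as in the statement, so that these points are $\gamma(\lambda_1),\dots,\gamma(\lambda_J)$ with $\lambda_k\in\DD_{1/2}$. Since $|\gamma'|\le1$, the $\lambda_k$ are $\delta/2$-separated.

\emph{Step 3: spreading the smallness.} The function $v(\lambda)=\sup_{\BB(\gamma(\lambda),r/2)}g$ is subharmonic and non-positive. By \eqref{eq:deepzeros}, $v\le-\Lambda/20$ on the discs $|\lambda-\lambda_k|\le r/2$. The function
\[
\omega(\lambda)=\sum_{k=1}^J\log\Big|\frac{\lambda-\lambda_k}{1-\bar\lambda_k\lambda}\Big|
\]
vanishes on $\partial\DD_1$ and is at most $-cJ$ on $\DD_{3/4}$. On the boundaries of the small discs,
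\[
\omega\ge-\log(C/r)-J\log(C/\delta)\ge-CJ\log L .
\]
By the maximum principle, $v\le c\Lambda\,\omega/(J\log L)$ outside the small discs. The lemma follows.
\end{proof}

Next we use the equation to straighten $\gamma$.

\begin{lemma}\label{lem:line}
There is a line $\Gamma=\{w_1+\kappa_jw_2=\mathrm{const}\}$ meeting $\BB_3$ such that $\psi\le-c\Lambda/\log^2L$ on $(\Gamma\times\C^{n-2})\cap\BB_{R/5}$.
\end{lemma}

\begin{proof}
Return to the original coordinates. A conormal of $\gamma$ is $\zeta(\lambda)=(-\gamma_2',\gamma_1')$. Put
\[
\eta=\max\Big(\rho^{1/2},\ \max_{|\lambda|\le1/4}|p(\zeta(\lambda))|\Big).
\]
We claim that there is a set $K\subset\overline\DD_{1/2}$ with $|K|_1\ge1/4$ such that
\begin{equation}\label{eq:thick}
\psi\le-\Lambda_1/2\ \text{ on }\BB\big((\gamma(\lambda),t),(\eta\tau)^C\big)\qquad\text{for }\lambda\in K,\ |t|\le R/5 .
\end{equation}
If $\eta=\rho^{1/2}$, then $(\eta\tau)^C\le r/2$, and Lemma \ref{lem:disc} gives the claim with $K=\overline\DD_{1/2}$.

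Otherwise let $K=\{\lambda\in\overline\DD_{1/2}:|p(\zeta(\lambda))|\ge\eta\}$. By the maximum principle $K$ meets every circle about the origin of radius between $1/4$ and $1/2$, so $|K|_1\ge1/4$. Let $\lambda\in K$ and $z=(\gamma(\lambda),t)$. Since $\rho^{3/4}$ is much smaller than $\eta$, the matrix $A=A(z,\zeta(\lambda))$ satisfies $|\det A^{\mathsf T}A|\ge\eta/2$. So its left inverse $(A^{\mathsf T}A)^{-1}A^{\mathsf T}$ has norm at most $C/\eta$.

Flatten the graph $\gamma(\DD_1)\times\C^{n-2}$ near $z$, so that it becomes a coordinate hyperplane. The first two derivatives of this change of variables and of its inverse are bounded by $\tau^{-C}$. On a ball of radius $\varrho=(\eta\tau)^C$ the left inverse persists, and we can solve the equation for the transversal derivative with coefficients bounded by $1/\varrho$. Now (A2), Lemma \ref{lem:disc} and $\nu\ge1$ give \eqref{eq:thick}.

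Comparing \eqref{eq:thick} with \eqref{eq:chain}, we find that $\eta\le e^{-c\Lambda_1}$. In particular, $\eta$ is smaller than any fixed power of $\tau$, and the radius in \eqref{eq:thick} is at least $\eta^C$.

By \eqref{eq:roots}, $p(\zeta)=p_0\prod_j(\gamma_1'+\kappa_j\gamma_2')$. Hence one of the factors has modulus at most $C\eta^{1/(2l)}$ on a subset of $\DD_{1/4}$ of content at least $c$. By (P1), for this $j$ we have $|\gamma_1'+\kappa_j\gamma_2'|\le\eta^c$ on $\overline\DD_{1/2}$.

Let $\Gamma$ be the corresponding line through $\gamma(0)$, and let $\pi$ be the orthogonal projection onto $\Gamma$. On $\overline\DD_{1/2}$, both $\gamma-\pi\gamma$ and its derivative are bounded by $\eta^c$. By \eqref{eq:thick} and \eqref{eq:thicken},
\[
\psi(w,t)\le-c\Lambda_1\qquad\text{for }w\in\pi\gamma(K),\ |t|\le R/5 .
\]
Since $|\gamma(\lambda)-\gamma(\lambda')|\ge c\tau|\lambda-\lambda'|$, the same inequality holds for $\pi\gamma$ with a smaller $c$. Thus $|\pi\gamma(K)|_1\ge c\tau$. It remains to apply (P1) to $\psi(\cdot,t)$ on the disc of radius $R/2$ in $\Gamma$ centered at the point nearest to the origin. This costs another factor of $\log L$.
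\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cyl}]
By the choice of $R$, the hyperplane $\Gamma\times\C^{n-2}$ contains a real point $x_*$ with $\BB(x_*,1)\subset\BB_{R/5}$. By \eqref{eq:chain}, Proposition \ref{prop:hyper} applies in this ball with $C\nu$ in place of $\nu$. It shows that $\psi\ge-C$ at some point of the hyperplane in this ball. This contradicts Lemma \ref{lem:line} for large $L$, because $\Lambda/\log^2L\to\infty$.
\end{proof}

\section{Multiscale regularization and zero counting}\label{sec:count}

In this section we prove Theorem \ref{thm:planes}. Put $\varphi=\log|F|$. For $z\in\BB_1$ and $\sigma\ge0$ define
\[
\varphi_\sigma(z)=\max_{|z'-z|\le e^{-\sigma}}\varphi(z'),\qquad\nu(z,\sigma)=-\partial_\sigma^+\varphi_\sigma(z),
\]
where $\partial^+$ is the right derivative. The function $\varphi_\sigma$ is continuous and psh in $z$, and convex in $\sigma$. Hence $\nu(z,\sigma)$ decreases to $\ord_zF$ as $\sigma\to\infty$.

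Since $\BB_1\subset\BB(z,2)\subset\BB(z,3)\subset\BB_4$, the slope of $\sup_{\BB(z,r)}\varphi$ with respect to $\log r$ is at most $3N$ for $r\le2$. In particular,
\begin{equation}\label{eq:apriori}
\nu(z,\sigma)\le3N,\qquad-4N(\sigma+1)\le\varphi_\sigma(z)\le0 .
\end{equation}
Fix a large number $L_0$, depending only on $n,l,\Theta,\eps$, and put
\[
L_{i+1}=L_i^{11/10},\qquad\beta_i=NL_i^{-20}.
\]
Note that $\beta_{i+1}=NL_i^{-22}$. We refer to the index $i\ge0$ as a \emph{stage}.

\subsection{Reduction to two variables}
Let $R$ be as in Proposition \ref{prop:cyl}. For $x\in B_{1/2}$ and small $\rho$, consider the averaged Levi matrix
\[
Q(x,\rho)=\rho^{2-2n}\int_{\BB(x,R\rho)}\Big(\frac{\partial^2\varphi}{\partial z_j\partial\bar z_k}\Big)_{j,k}.
\]
It is positive semidefinite. It is also real, because $\varphi(\bar z)=\varphi(z)$.

\begin{dfn}
The point $x$ is \emph{flat at scale $\rho$} if the third largest eigenvalue of $Q(x,\rho)$ is at most $N\rho^{1/4}$. If $n=2$, every point is flat.
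\end{dfn}

At a flat point, let $T(x,\rho)\subset\R^n$ be the span of eigenvectors for the $n-2$ smallest eigenvalues, chosen in a Borel way.

\begin{lemma}\label{lem:flat}
Let $\rho=e^{-\sigma}$ with $\sigma\ge L_0/2$. The points of $B_{1/2}$ which are not flat at scale $\rho$ are covered by $C\sigma^3\rho^{9/4-n}$ balls of radius $\rho$ centered in $B_{1/2}$.
\end{lemma}

\begin{proof}
Let $\theta\ge0$ be a smooth radial function of integral one, supported in $\BB_{3R}$ and positive on $\overline\BB_{2R}$. Let $v$ be the convolution of $\varphi$ with $\rho^{-2n}\theta(\cdot/\rho)$. By \eqref{eq:apriori} and the mean value inequality, $-CN\sigma\le v\le0$ on $\BB_1$.

For a set $I$ of three indices, let $\det_I$ be the corresponding principal minor of the Levi matrix of $v$. Let $\Sigma_I$ be the set of $z\in\BB_{3/4}$ whose coordinates outside $I$ are real. Apply (P3) in the variables indexed by $I$, and integrate over the remaining real variables. This gives
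\[
\sum_I\int_{\Sigma_I}{\det}_I\le C(N\sigma)^3 .
\]
On $\BB(x,\rho/2)$ the Levi matrix of $v$ is at least $c\rho^{-2}Q(x,\rho)$. If $x$ is not flat, then $\sum_I\det_I\ge c\rho^{-6}N^3\rho^{3/4}$ on this ball, and the same bound holds for one fixed $I$ determined by $Q(x,\rho)$. The set $\Sigma_I\cap\BB(x,\rho/2)$ has volume $c\rho^{n+3}$. So the ball contributes at least $cN^3\rho^{n-9/4}$ to the left-hand side. Now take a maximal $\rho$-separated set of non-flat points.
\end{proof}

The exceptional balls of Theorem \ref{thm:planes} are the balls of Lemma \ref{lem:flat}, taken for all integers $\sigma\ge L_0/2$. For large $L_0$ their radii are at most $\eps$, and
\[
\sum_k r_k^{n-2}\le C\sum_{\sigma\ge L_0/2}\sigma^3e^{-\sigma/4}\le\eps .
\]
Every $x\in Z'$ is flat at all these scales.

\subsection{Necks}
Call $x\in Z'$ \emph{heavy at stage $i$} if $\nu(x,L_i)\ge\beta_{i+1}$.

Let $x$ be heavy at stage $i$, and write $L=L_i$. By \eqref{eq:apriori}, the monotone function $\log\nu(x,\cdot)$ varies by at most $23\log L$ on $[L/2,L]$. This interval contains $c\sqrt L$ disjoint intervals $[\sigma-\sqrt L,\sigma+\sqrt L]$ with integer centers. Take the least integer $\sigma$ for which such an interval lies in $[L/2,L]$ and the variation on it is at most $\frac12L^{-1/4}$. Put
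\[
\rho=\rho_i(x)=e^{-\sigma},\qquad\nu=\nu_i(x)=\nu(x,\sigma),\qquad\mu=\varphi_\sigma(x).
\]
Then $\nu\ge\beta_{i+1}$, $\nu\ge\ord_xF\ge1$, and
\begin{equation}\label{eq:pinch}
|\varphi_{\sigma+h}(x)-\mu+\nu h|\le L^{-1/4}\nu|h|\le L^{1/4}\nu\qquad\text{for }|h|\le\sqrt L .
\end{equation}

Let $\cG_x$ be the set of planes $V$ with the following property. For every stage $i$ at which $x$ is heavy, the orthogonal projection $\pi$ onto $T(x,\rho_i(x))^\perp$ satisfies $|\pi v|\ge|v|/L_i$ for all $v\in V$. For a given $i$, this excludes a set of planes of measure at most $CL_i^{-c}$. Hence $\cG_x$ has measure at least $1-\eps$ if $L_0$ is large.

From now on we fix an affine plane $y+V$ and denote its complexification by $\Pi$. A point $x\in Z'\cap(y+V)$ with $V\in\cG_x$ will be called \emph{good}.

\begin{lemma}\label{lem:spheres}
Let $x$ be good and heavy at stage $i$. Each of the intervals $[\rho/20,\rho/10]$ and $[\rho/2,\rho]$ contains a radius $\rho'$ such that
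\[
\varphi_{L_{i+1}}(z)\ge\mu-L^{1/4}\nu\qquad\text{for all }z\in\Pi\text{ with }|z-x|=\rho' .
\]
\end{lemma}

\begin{proof}
Rotate the real coordinates so that $T(x,\rho)=\{0\}\times\R^{n-2}$, and set
\[
\psi(z)=\nu^{-1}\Big(\varphi(x+\rho z)-\sup_{\BB(x,R\rho)}\varphi\Big).
\]
The leading coefficients of the rescaled operator vary by at most $C\rho$. Together with \eqref{eq:pinch}, this shows that the hypotheses of Proposition \ref{prop:cyl} hold. We use its notation $r$, $\Lambda$, $Y$.

Let $Y'$ be the set of $z\in\BB_1$ such that $x+\rho z\in\Pi$ and $\varphi_{L_{i+1}}(x+\rho z)<\mu-L^{1/4}\nu$. We claim that $w\in Y$ whenever $z=(w,t)\in Y'$.

Indeed, $\psi\le-L^{1/4}$ on $\BB(z,e^{-L^{11/10}})$. Since $\log(1/r)\ge cL$, implication \eqref{eq:thicken} gives $\psi\le-cL^{3/20}$ on $\BB(z,2r)$. Let $\tilde\psi$ be the mollification of $\psi$ by a standard radial kernel supported in $\BB_r$. Then $\psi\le\tilde\psi\le0$, and $\tilde\psi\le-cL^{3/20}$ on $\BB(z,r)$.

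For a unit vector $e\in\{0\}\times\C^{n-2}$, flatness and the bound $\nu\ge NL^{-22}$ give
\[
0\le\partial_e\bar\partial_e\tilde\psi\le Cr^{-2n}N\rho^{1/4}/\nu\le C\rho^{1/20}L^{22}\le1\qquad\text{on }\BB_{R-1}.
\]
Let $z'\in\BB(z,r)$. On the disc $\{z'+\lambda e:|\lambda|<R/2\}$, the function $\tilde\psi$ therefore differs from a non-positive harmonic function by at most $C$. By Harnack's inequality,
\[
\tilde\psi(z'+\lambda e)\le\tfrac15\tilde\psi(z')+C\le-\Lambda\qquad\text{for }|\lambda|\le R/3 .
\]
This proves the claim.

Since $V\in\cG_x$, the projection $z\mapsto w$ has an $L$-Lipschitz inverse on the complexification of $V$. By Proposition \ref{prop:cyl}, $|Y'|_1\le L|Y|_1\le1/L$. So the set of norms of points of $Y'$ has measure at most $1/L$, and the lemma follows.
\end{proof}

\subsection{Conservation of mass}
For $j\ge0$ define a function on $\BB_1$ by
\begin{equation}\label{eq:Psi}
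\Psi_j=\sup_{i\ge j}\,(\varphi_{L_i}-\beta_i).
\end{equation}
Since $\varphi_{L_i}$ decreases with $i$, the maximum over $j\le i\le I$ is within $\beta_I$ of $\Psi_j$. Hence $\Psi_j$ is continuous and psh. Let $\mathfrak m_j=(dd^c\Psi_j|_\Pi)^2$ be the Monge--Amp\`ere measure of its restriction to $\Pi$.

At a point $x\in Z'$ the terms in \eqref{eq:Psi} tend to $-\infty$, so the supremum is attained at some stage $i=i_j(x)\ge j$. \emph{The point $x$ is heavy at this stage.} Indeed, $\varphi_{L_i}(x)-\varphi_{L_{i+1}}(x)\ge\beta_i-\beta_{i+1}\ge\beta_i/2$, and by convexity
\[
\nu(x,L_i)\ge\frac{\beta_i}{2L_{i+1}}=\tfrac12NL_i^{-21.1}\ge\beta_{i+1}.
\]

\begin{lemma}\label{lem:mass}
Let $x$ be good, and let $i=i_j(x)$, $\rho=\rho_i(x)$, $\nu=\nu_i(x)$. With $\eps_i=CL_i^{-1/4}$ we have
\begin{align}
\mathfrak m_{i+1}(\BB(x,\rho/2))&\le(1+\eps_i)\,\nu^2,\label{eq:U}\\
\nu^2&\le(1+\eps_i)\,\mathfrak m_j(\BB(x,\rho/10)).\label{eq:L}
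\end{align}
\end{lemma}

\begin{proof}
Put $L=L_i$, $\ell=\sqrt L/2$ and $a=2L^{1/4}$. Both $\Psi_{i+1}$ and $\Psi_j$ are at least $\varphi_{L_{i+1}}-\beta_{i+1}$, and $\beta_{i+1}\le\nu$. So both are at least $\mu-a\nu$ on the two spheres of Lemma \ref{lem:spheres}. We shall apply Lemma \ref{lem:neck} to $(\Psi_{i+1}-\mu)/\nu$ and to $(\Psi_j-\mu)/\nu$, after rescaling one of these spheres to the unit sphere.

If $|z-x|\le\rho e^\ell$, then by \eqref{eq:pinch}
\[
\Psi_{i+1}(z)\le\varphi_{L_{i+1}}(z)\le\varphi_{\sigma-\ell-1}(x)\le\mu+\nu(\ell+a).
\]
Lemma \ref{lem:neck}(1), applied with the larger sphere, gives \eqref{eq:U}.

Now let $|z-x|\le\rho e^{-\ell}/10$. We estimate each term $\varphi_{L_k}(z)-\beta_k$ of $\Psi_j(z)$. If $k\ge i$, then $e^{-L_k}\le\rho e^{-2\ell}$, so the term is at most $\varphi_{\sigma+\ell}(x)$. If $j\le k<i$, then the slope bound and the choice of $i$ give
\[
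\varphi_{L_k}(z)-\beta_k\le\varphi_{L_k}(x)-\beta_k+3N\rho e^{L_k}\le\varphi_L(x)+3N\exp\big(L^{10/11}-L/2\big).
\]
The right-hand side is at most $\varphi_{\sigma+\ell}(x)+\beta_{i+1}$. By \eqref{eq:pinch} we conclude that $\Psi_j(z)\le\mu+\nu(-\ell+a)$. Lemma \ref{lem:neck}(2), applied with the smaller sphere, gives \eqref{eq:L}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:planes}}
Put $K_j=\prod_{i\ge j}(1+\eps_i)^2$. These products converge and do not depend on $N$. For $X\subset\Pi$, let $\mathcal N_j(X)$ be the $e^{-L_j/2}$-neighbourhood of $X$ in $\Pi$. Fix a finite set $X_0$ of good points. We prove by downward induction on $j$ that
\begin{equation}\label{eq:ind}
\sum_{x\in X}(\ord_xF)^2\le K_j\,\mathfrak m_j(\mathcal N_j(X))\qquad\text{for all }X\subset X_0 .
\end{equation}

For $x\in X$, let $\rho_x$ and $\nu_x$ be the values of $\rho_i(x)$ and $\nu_i(x)$ at $i=i_j(x)$. Since $\rho_x\le e^{-L_j/2}$, the balls $\Pi\cap\BB(x,\rho_x/10)$ lie in $\mathcal N_j(X)$. For all sufficiently large $j$ they are disjoint, and \eqref{eq:ind} follows from \eqref{eq:L} and $\ord_xF\le\nu_x$.

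Suppose that \eqref{eq:ind} holds for all indices greater than $j$. Select disjoint balls among the $\BB(x,\rho_x/10)$ greedily, in order of decreasing radius. Then $X$ is covered by the sets $X_x=X\cap\BB(x,\rho_x/5)$, where $x$ runs over the selected centers.

Let $x$ be a selected center and $i=i_j(x)$. Since $e^{-L_{i+1}/2}\le e^{-L_i}/10\le\rho_x/10$, we have $\mathcal N_{i+1}(X_x)\subset\BB(x,\rho_x/2)$. The induction hypothesis for $i+1$ and Lemma \ref{lem:mass} give
\begin{align*}
\sum_{x'\in X_x}(\ord_{x'}F)^2&\le K_{i+1}\,\mathfrak m_{i+1}(\BB(x,\rho_x/2))\\
&\le K_{i+1}(1+\eps_i)^2\,\mathfrak m_j(\BB(x,\rho_x/10))\le K_j\,\mathfrak m_j(\BB(x,\rho_x/10)).
\end{align*}
Summing over the selected centers proves \eqref{eq:ind}.

Now take $j=0$. By \eqref{eq:apriori}, $-CL_0N\le\Psi_0\le0$ on $\BB_1$. By (P3),
\[
\sum_{x\in X_0}(\ord_xF)^2\le K_0\,\mathfrak m_0(\BB_{3/4})\le CK_0L_0^2N^2 .
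\]
Since $X_0$ was an arbitrary finite set of good points, the theorem follows. \qed

\section{The proof of the main result}\label{sec:main}

In this section the constants may depend on $D$.

\subsection{Systems of first order}
Let $q=1$. Separating real and imaginary parts, we may assume that the operator and the solution $F=u$ are real. The zero set $Z$ of $F$ is real-analytic, so it is a locally finite union of analytic submanifolds. By the Cauchy--Kovalevskaya theorem none of them is a hypersurface. Let $Z^*$ be the union of the strata of dimension $n-2$. It has full $\cH^{n-2}$-measure in $Z$. Write
\[
\mathcal M(S)=\int_{Z\cap S}(\ord_xF)^2\,d\cH^{n-2}(x).
\]

First suppose that we are in the setting of Theorem \ref{thm:planes}. For $x\in Z^*$, let $J(x,V)\le1$ be the Jacobian of the orthogonal projection of $T_xZ^*$ to $V^\perp$. Its average over $V\in G(2,n)$ is a constant $c_n>0$. Take $\eps=\min(c_n/2,2^{-n})$, so that $\int_{\cG_x}J(x,V)\,dV\ge c_n/2$. By the area formula and Theorem \ref{thm:planes},
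\begin{equation}\label{eq:crofton}
\frac{c_n}2\,\mathcal M(Z')\le\int_{G(2,n)}\int_{V^\perp\cap B_1}\ \sum_{x\in Z'\cap(y+V):\ V\in\cG_x}(\ord_xF)^2\,dy\,dV\le CN^2 .
\end{equation}

Now let $F$ be as in Theorem \ref{thm:main}. By (A1), it extends to a fixed complex neighbourhood of $\overline B_{7/4}$, where $|F|\le C\sup_{B_2}|F|$. By \eqref{eq:chain} and convexity, there is $r_0\in(0,1/4)$ such that
\[
\sup_{\BB(x,8r)}|F|\le e^{CN}\sup_{\BB(x,2r)}|F|\qquad\text{for }x\in B_{3/2},\ r\le r_0 .
\]
So a constant multiple of $z\mapsto F(x+2rz)$ satisfies the hypotheses of Theorem \ref{thm:planes}, with $CN$ in place of $N$ and with $\Theta$ independent of $x$ and $r$. By \eqref{eq:crofton}, for every such ball $B(x,r)$ there are balls $B(x_k,r_k)$ centered in it with
\[
\mathcal M\Big(B(x,r)\setminus\bigcup_kB(x_k,r_k)\Big)\le CN^2r^{n-2},\qquad r_k\le\frac r2,\qquad\sum_kr_k^{n-2}\le\frac{r^{n-2}}2 .
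\]
For $n=2$ there are no such balls.

Start from $B(x,r_0)$ with $x\in B_1$, and apply this statement repeatedly to the new balls. All centers remain in $B_{3/2}$. The balls of generation $m$ satisfy $\sum r^{n-2}\le2^{-m}r_0^{n-2}$. Hence the set of points covered by every generation has $\cH^{n-2}$-measure zero. The remaining points contribute at most $CN^2r_0^{n-2}\sum_m2^{-m}$. Covering $B_1$ by finitely many balls of radius $r_0$, we obtain $\mathcal M(B_1)\le CN^2$.

\subsection{General case}
Let $F=(F_\alpha)_{|\alpha|<q}$, where $F_\alpha=\partial^\alpha u$. The zero set of $F$ is $\Sing(u)$, and $\ord_xF=m_x(u)$ on this set. The function $F$ solves the following system of first order, in which $e_j$ denote the unit multi-indices:
\begin{itemize}
\item $\partial_jF_\alpha=F_{\alpha+e_j}$ for $|\alpha|\le q-2$;
\item $\partial_jF_\alpha=\partial_kF_{\alpha'}$ for $|\alpha|=|\alpha'|=q-1$ with $\alpha+e_j=\alpha'+e_k$;
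\item the equation $Du=0$, written in terms of $F$ and its first derivatives.
\end{itemize}
This system is elliptic. Indeed, let $(v_\alpha)$ be in the kernel of its symbol at a real $\xi\ne0$. The first group of equations gives $v_\alpha=0$ for $|\alpha|\le q-2$. The second gives $v_\alpha=\xi^\alpha v$ for $|\alpha|=q-1$, with some vector $v$. The third gives $v=0$, by the ellipticity of $D$.

The previous subsection used only two properties of $F$. These are an upper bound on a complex neighbourhood of $\overline B_{7/4}$, and the fact that $\sup_{B_1}|F|$ is at least $e^{-CN}$ times this bound. Both follow from interior estimates for $D$ and from $|F|\ge|u|$. This completes the proof of Theorem \ref{thm:main}. \qed

\section{Proofs of applications}\label{sec:appl}

\subsection{Proof of Theorem \ref{thm:eig}}
We use the standard device of adding a variable, as in \cite{Lin,Kuk}. Complexify $E$ if necessary, and suppose first that $M$ is closed. The principal symbol of $D$ is Hermitian, and invertible for $\xi\ne0$. Hence
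\[
\widetilde D=D-i(-i\partial_t)^q
\]
is elliptic on $M\times\R$. It has analytic coefficients and does not depend on $\lambda$. Choose $\kappa\in\C$ with $i\kappa^q=\lambda$, and put $u(x,t)=e^{i\kappa t}s(x)$. Then
\[
\widetilde Du=0,\qquad\Sing(u)=\Sing(s)\times\R,\qquad m_{(x,t)}(u)=m_x(s).
\]

Normalize $s$ by $\max|s|=1$, and put $N=(|\lambda|+1)^{1/q}$. By analytic regularity, $u$ extends to a fixed complex neighbourhood of $M\times[-1,1]$, where $|u|\le e^{CN}$. Since $M$ is connected, \eqref{eq:chain} shows that the supremum of $|u|$ over any complex coordinate ball of fixed radius centered on $M\times\{0\}$ is at least $e^{-CN}$. By (A3), the same holds for real balls.

Thus Theorem \ref{thm:main} applies in dimension $n+1$, with $CN$ in place of $N$, in finitely many coordinate balls. These balls cover $M\times[-c,c]$ for some $c>0$. Summing the estimates and dividing by $2c$ gives the theorem.

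If $\partial M\ne\emptyset$, take $\widetilde D=D+(-i\partial_t)^q$ and $\kappa^q=-\lambda$ instead. This operator is strongly elliptic, and $u$ satisfies Dirichlet conditions on the analytic boundary $\partial M\times\R$. By analytic regularity up to the boundary \cite{MN}, $u$ again extends to a fixed complex neighbourhood of $M\times[-1,1]$ with $|u|\le e^{CN}$. The extension solves the same equation by analytic continuation, and the argument is unchanged. \qed

\subsection{Proofs of Corollaries \ref{cor:dirac} and \ref{cor:courant}}
For $q=1$ we have $\Sing(s)=\{s=0\}$ and $m_x(s)\ge1$ on this set, which gives Corollary \ref{cor:dirac}. For $n=2$, the measure $\cH^{n-2}$ is the counting measure, and Weyl's law gives $(\lambda_j+1)^{2/q}\le Cj$. This proves Corollary \ref{cor:courant}. \qed

\end{document}
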